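\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=22mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Subelliptic harmonic maps into CAT(0) spaces]{Lipschitz regularity of harmonic maps into CAT(0) spaces in the subriemannian setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

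\begin{document}

\begin{abstract}
We study maps into a complete CAT(0) space which minimize the energy associated with a system of H\"ormander vector fields. We prove that they are locally Lipschitz, with no restriction on the step and no equiregularity assumption. The Lipschitz bound holds for the Euclidean distance, and hence also for the Carnot--Carath\'eodory distance. Its constant does not depend on the target.

In Carnot groups we show that the Korevaar--Schoen energy of CAT(0)-valued maps exists and equals the horizontal energy, and we obtain a Liouville theorem for each layer of the stratification.
\end{abstract}

\maketitle

\section{Introduction}

Lipschitz continuity is the basic regularity property of harmonic maps into singular spaces of nonpositive curvature. For Riemannian domains it was proved by Gromov--Schoen \cite{gs} when the target is a complex, and by Korevaar--Schoen \cite{ks} for all CAT(0) targets. It was extended to Alexandrov domains by Zhang--Zhu \cite{zz}, and to RCD domains by Gigli \cite{gig} and Mondino--Semola \cite{ms}; see also \cite{gen} for CAT$(\kappa)$ targets. In all these results the domain has, at least locally, a lower curvature bound. Subriemannian manifolds have no such bound, even in the synthetic sense \cite{jui}.

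Subelliptic harmonic maps were introduced, for smooth targets, by Jost--Xu \cite{jx}. For nonpositively curved metric targets, Gui--Jost--Li-Jost \cite{gjl} proved their H\"older continuity, see also \cite{jost}. This left open whether they are Lipschitz. Assimos--Gui--Jost \cite{agj} gave a positive answer for the Heisenberg groups. To our knowledge the problem has remained open for other Carnot groups and for general subriemannian manifolds. In this paper we solve it for all smooth bracket generating systems.

\subsection{Main results}
Let $X=(X_1,\ldots,X_m)$ be smooth vector fields on an open set $\Om\subset\R^n$ satisfying \emph{H\"ormander's condition}: together with their iterated commutators they span $\R^n$ at every point. Let $(Y,d)$ be a complete CAT(0) space, not necessarily locally compact. The space $HW^{1,2}_{loc}(\Om,Y)$ consists of the maps whose metric derivatives $|X_iu|$ are locally square integrable, see Section~\ref{sec:sob}. We set
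\[
e(u)=\sum_{i=1}^m|X_iu|^2,\qquad E(u;U)=\int_Ue(u)\ud x .
\]

\begin{definition}\label{def:harm}
A map $u\in HW^{1,2}_{loc}(\Om,Y)$ is \emph{harmonic} if $E(u;U)\le E(w;U)$ whenever $U\Subset\Om$ is open and $w\in HW^{1,2}_{loc}(\Om,Y)$ agrees with $u$ outside a compact subset of $U$.
\end{definition}

Below $\Lip u(x)=\limsup_{y\to x}d(u(x),u(y))/|x-y|$ is the slope for the \emph{Euclidean} distance.

\begin{theorem}\label{thm:main}
Every harmonic map $u:\Om\to Y$ has a representative which is locally Lipschitz with respect to the Euclidean distance. For open sets $U\Subset U'\Subset\Om$ there is $C=C(X,U,U')$, independent of $u$ and $Y$, such that
\[
\sup_U\,(\Lip u)^2\le C\min\Big\{E(u;U'),\ \inf_{p\in Y}\int_{U'}d^2(u,p)\ud x\Big\}.
\]
\end{theorem}

The Carnot--Carath\'eodory distance $d_X$ locally satisfies $|x-y|\le Cd_X(x,y)$, so $u$ is locally Lipschitz for $d_X$ as well. The Euclidean statement is stronger: in step $s$, a $d_X$-Lipschitz map is in general only $1/s$-H\"older for the Euclidean distance. Theorem~\ref{thm:main} applies to every subriemannian manifold with a smooth positive measure, because in a chart a density $\mu$ is absorbed by replacing $X_i$ with $\sqrt\mu\,X_i$.

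In a Carnot group the energy can also be defined by averaging over balls. The next result shows that this leads to the same harmonic maps. Let $\G$ have Lie algebra $\mathfrak g_1\oplus\cdots\oplus\mathfrak g_s$ and dilations $\delta_r$. Let $\rho$ be a pseudonorm on $\G$, that is, a continuous symmetric $1$-homogeneous function which is positive away from the identity. Write $B^\rho_R=\{\rho<R\}$, and let $z^{(1)}$ be the $\mathfrak g_1$-component of $\log z$. The approximate Korevaar--Schoen densities are
\[
e_r(u)(x)=\frac12\fint_{B^\rho_1}\frac{d^2(u(x\,\delta_rz),u(x))}{r^2}\ud z .
\]
Choose a basis $X_1,\ldots,X_m$ of $\mathfrak g_1$, regarded as left-invariant fields, such that
\begin{equation}\label{eq:basis}
\frac12\fint_{B^\rho_1}z^{(1)}\otimes z^{(1)}\ud z=\sum_{i=1}^mX_i\otimes X_i .
\end{equation}
For the Kor\'anyi gauge this is a multiple of an orthonormal basis.

\begin{theorem}\label{thm:ks}
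Let $\Om\subset\G$ be open and $u\in L^2_{loc}(\Om,Y)$. Then $u\in HW^{1,2}_{loc}(\Om,Y)$ if and only if $\liminf_{r\to0}\int_Ue_r(u)\ud x<\infty$ for all $U\Subset\Om$. In this case
\[
\lim_{r\to0}\int\varphi\,e_r(u)\ud x=\int\varphi\,e(u)\ud x,\qquad\varphi\in C_c(\Om).
\]
In particular, local minimizers of the Korevaar--Schoen energy are locally Lipschitz.
\end{theorem}

The existence and lower semicontinuity of this limit for metric targets is mentioned as open in \cite[Section 2.3]{aks}. Theorem~\ref{thm:ks} settles the case of CAT(0) targets only. Since Theorem~\ref{thm:main} controls all directions, scaling gives an estimate for each layer.

\begin{corol}\label{cor:liouville}
Let $1\le k\le s$ and $Z\in\mathfrak g_k$. If $u:B^\rho_{2R}\to Y$ is harmonic and $p\in Y$, then
\[
\big\||Zu|\big\|_{L^\infty(B^\rho_R)}\le\frac{C(\G,\rho,Z)}{R^k}\Big(\fint_{B^\rho_{2R}}d^2(u,p)\ud x\Big)^{1/2}.
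\]
If $u:\G\to Y$ is harmonic and $d(u(x),p)=o(\rho(x)^k)$ at infinity, then $u$ is constant on the cosets of $\exp(\mathfrak g_k\oplus\cdots\oplus\mathfrak g_s)$.
\end{corol}

Thus harmonic maps of sublinear growth are constant, and those of subquadratic growth factor through the abelianization. The coordinate functions of the Heisenberg group show that both growth rates are optimal.

\subsection{Overview and strategy}
The linear theory gains regularity by differentiating the equation and commuting derivatives. A map into a metric space has no second derivatives to commute. Our approach resembles the way Adamowicz--Kijowski--Soultanis \cite[Section 3.1]{aks} avoid second derivatives in their study of asymptotic mean values. They work at a positive scale $r$ and split the averaging kernel according to its symmetry under $x\leftrightarrow y$. A Green formula then expresses the symmetric part through the approximate Korevaar--Schoen energy, so that only this first order quantity has to converge.

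We work with the functions
\[
D(x,y)=d^2(u(x),u(y)),\qquad H_r(x,v)=r^{-2}D(x,x+rv).
\]
Suppose first that $u$ has finite Euclidean energy. The mixed derivatives of $D$ then define a nonnegative quadratic form, which for a linear target would be $|\partial_\xi u(x)-\partial_\zeta u(y)|^2$. We evaluate it in two ways. The first expression is symmetric in $(x,y)$, and a Green formula bounds it by the approximate energy (Proposition~\ref{prop:green}). The second is antisymmetric. Its most singular terms cancel, and its limit as $r\to0$ contains the derivative of $u$ along a commutator (Proposition~\ref{prop:bracket}). The Cauchy--Schwarz inequality links the two and controls one commutator after another. This is the main new step. In Section~\ref{sec:reg} we remove the finiteness assumption by elliptic regularization and pass from $L^2$ to $L^\infty$. Section~\ref{sec:carnot} treats Carnot groups.

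Several tools are borrowed. The pull-back tensor and the interpolation estimates are due to Korevaar--Schoen \cite{ks}. The mixed derivative of $D$ is an infinitesimal form of the quasi-inner product of Berg--Nikolaev \cite{bn}. Doubling the variables is also central in \cite{zz,gig,ms}, where it is combined with the Hopf--Lax formula. The operator $\widehat L$ below generates the synchronous coupling of two diffusions; see Kendall \cite{ken} for couplings in the theory of harmonic maps. The use of parallel lines in the proof of Theorem~\ref{thm:ks} follows an idea of Pauls \cite{pauls}.

\section{Preliminaries}

\subsection{Notation and conventions}
Balls $B_R$ without a superscript are Euclidean, and integrals are taken with respect to the Lebesgue measure. For a real function we write $X\varphi=(X_1\varphi,\ldots,X_m\varphi)$. The sub-Laplacian is
\[
L=-\sum_{i=1}^mX_i^*X_i=\sum_{i=1}^mX_i^2+X_0,\qquad X_0=\sum_{i=1}^m(\dv X_i)X_i .
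\]
For $I=(i_1,\ldots,i_k)$ we put $|I|=k$ and $X_I=[X_{i_1},[X_{i_2},\ldots,X_{i_k}]]$. We fix a radial function $0\le\vartheta\in C_c^\infty(\{|v|<1\})$ with $\int v_jv_k\vartheta\ud v=\delta_{jk}$.

\subsection{H\"ormander vector fields}\label{sec:hor}
The operator $L$ is hypoelliptic \cite{hor}. Moreover, every point of $\Om$ has a neighbourhood $U$ with the following properties, see \cite{nsw,sc} and \cite[Section 2]{cdg}. First,
\begin{equation}\label{eq:poinc}
\int\varphi^2\ud x\le C\int|X\varphi|^2\ud x
\end{equation}
for all $\varphi\in L^2$ with $X\varphi\in L^2$ and compact support in $U$. Second, the volume $\nu(x,t)$ of the $d_X$-ball with centre $x\in U$ and small radius $t$ is doubling in $t$, and $\nu(x,t)\ge ct^N$ for some $N>1$. Third, if $n\ge3$, there is a kernel $\Gamma\ge0$ on $U\times U$, smooth off the diagonal, with $L\Gamma(\cdot,y)=-\delta_y$ and
\begin{equation}\label{eq:gamma}
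\Gamma(x,y)\le C\frac{d_X(x,y)^2}{\nu(x,d_X(x,y))},\qquad|X\Gamma(\cdot,y)|(x)\le C\frac{d_X(x,y)}{\nu(x,d_X(x,y))}.
\end{equation}

\subsection{CAT(0) spaces and Sobolev maps}\label{sec:sob}
Let $p_t=(1-t)p+tq$ and $p'_t=(1-t)p'+tq'$, $t\in[0,1]$, denote constant speed geodesics in $Y$. We use the following standard inequalities, see \cite[Section 2.1]{ks} and \cite[Section 2]{sturm}:
\begin{gather}
d^2(p_{1/2},p')\le\tfrac12d^2(p,p')+\tfrac12d^2(q,p')-\tfrac14d^2(p,q),\label{eq:cn}\\
d(p_t,p'_t)\le(1-t)\,d(p,p')+t\,d(q,q'),\label{eq:conv}\\
d^2(p_{1/2},p'_{1/2})\le\tfrac12d^2(p,p')+\tfrac12d^2(q,q')-\tfrac14\big(d(p,q)-d(p',q')\big)^2,\label{eq:mid}\\
\big|d^2(p',q')-d^2(p',q)-d^2(p,q')+d^2(p,q)\big|\le2\,d(p,p')\,d(q,q').\label{eq:quad}
\end{gather}
Every probability measure $\mu$ on $Y$ with separable support and finite first moment has a barycenter $b(\mu)$, and $b(\delta_p)=p$. By \cite[Theorem 6.3]{sturm} and Kantorovich duality,
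\begin{equation}\label{eq:bar}
d(b(\mu),b(\mu'))\le\sup\Big\{\int\psi\ud(\mu-\mu'):\ \psi:Y\to\R\text{ is $1$-Lipschitz}\Big\}.
\end{equation}

\subsubsection*{Derivatives along vector fields}
The space $L^2_{loc}(\Om,Y)$ consists of the measurable, essentially separably valued maps with $d(u,p)\in L^2_{loc}$. Let $Z$ be a smooth vector field. Following \cite{amb,resh}, we say that $u$ \emph{has a $Z$-derivative} if there is $g\in L^2_{loc}(\Om)$ such that, for every $1$-Lipschitz $\psi:Y\to\R$, the distribution $Z(\psi\circ u)$ is a function with $|Z(\psi\circ u)|\le g$ a.e. The least such $g$ is denoted by $|Zu|$. Requiring this for $X_1,\ldots,X_m$ defines $HW^{1,2}_{loc}(\Om,Y)$, and requiring it for $\partial_1,\ldots,\partial_n$ defines $W^{1,2}_{loc}(\Om,Y)$.

If $u_j\to u$ in $L^2$ and $|Zu_j|\rightharpoonup g$ in $L^2$, then $|Zu|\le g$ directly from the definition. Hence $\int|Zu|^2$ is lower semicontinuous under $L^2$-convergence. The next lemma is the usual description along curves, cf.\ \cite[Section 1.9]{ks}.

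\begin{lemma}\label{lem:curves}
A map $u\in L^2_{loc}(\Om,Y)$ has a $Z$-derivative if and only if, in each flow box of $Z$, it has a representative which is absolutely continuous on almost every integral curve, and the metric speed, extended by zero to $\{Z=0\}$, lies in $L^2_{loc}(\Om)$. In this case $|Zu|$ equals that speed. Moreover $|Zu|=\sup_k|Z\,d(u,p_k)|$ a.e., for any sequence $(p_k)$ dense in the essential range of $u$.
\end{lemma}

\begin{proof}
In a flow box this follows from the scalar case and the identity $d(p,q)=\sup_k|d(p,p_k)-d(q,p_k)|$ on the essential range. It remains to see that the zero set of $Z$ does not contribute to distributional derivatives. Let $\chi_t=\chi(|Z|/t)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Locally $|Z\chi_t|\le C\mathbf 1_{\{0<|Z|\le2t\}}$, and $\dv Z=0$ a.e.\ on $\{Z=0\}$. Thus $\int f\dv(\chi_t\varphi Z)\to\int f\dv(\varphi Z)$ as $t\to0$, for all $f\in L^1_{loc}$ and $\varphi\in C_c^\infty$.
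\end{proof}

Suppose that $u$ has a $Z$-derivative, that $Z$ has no zeros, and that its flow $\Phi_t$ preserves the measure. Then
\begin{equation}\label{eq:dq}
\frac{d(u\circ\Phi_r,u)}r\le\int_0^1|Zu|\circ\Phi_{rt}\ud t,\qquad\frac{d(u\circ\Phi_r,u)}r\longrightarrow|Zu|\quad\text{in }L^2_{loc}.
\end{equation}
Indeed, the quotients converge a.e.\ along every sequence $r\to0$, and their majorants converge in $L^2_{loc}$.

\begin{lemma}\label{lem:interp}
Let $u$ and $u'$ have $Z$-derivatives, let $\eta:\Om\to[0,1]$ be smooth, and put $w=(1-\eta)u+\eta u'$. Then $w$ has a $Z$-derivative, and
\begin{itemize}
\item[(a)] $|Zw|\le(1-\eta)|Zu|+\eta|Zu'|+|Z\eta|\,d(u,u')$;
\item[(b)] if $\eta\equiv\frac12$, then $|Zw|^2\le\frac12|Zu|^2+\frac12|Zu'|^2-\frac14|Z\,d(u,u')|^2$;
\item[(c)] if $u'\equiv p$, then $|Zw|^2\le(1-\eta)^2|Zu|^2-(1-\eta)\,Z\eta\;Zd^2(u,p)+|Z\eta|^2d^2(u,p)$.
\end{itemize}
\end{lemma}

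\begin{proof}
We argue along integral curves, using Lemma~\ref{lem:curves}. Claims (a) and (b) follow from \eqref{eq:conv} and \eqref{eq:mid}. For (c) put $\lambda=1-\eta$ and $\ell=d(u,p)$. Comparison with a Euclidean triangle gives
\[
d^2(w(x),w(y))\le\big((\lambda\ell)(x)-(\lambda\ell)(y)\big)^2+\lambda(x)\lambda(y)\big[d^2(u(x),u(y))-(\ell(x)-\ell(y))^2\big].
\]
Hence $|Zw|^2\le|Z(\lambda\ell)|^2+\lambda^2(|Zu|^2-|Z\ell|^2)$, which is (c).
\end{proof}

If $u$ is harmonic, we take $\eta=t\varphi$ in (c) and let $t\to0^+$. This gives the familiar inequality
\begin{equation}\label{eq:sub}
\int d^2(u,p)\,L\varphi\ud x\ge2\int\varphi\,e(u)\ud x,\qquad p\in Y,\quad0\le\varphi\in C_c^\infty(\Om).
\end{equation}

\subsubsection*{The pull-back tensor}
The following is a form of \cite[Theorem 2.3.2]{ks}.

\begin{lemma}\label{lem:tensor}
Let $u\in W^{1,2}_{loc}(\Om,Y)$. There is a locally integrable field $h$ of nonnegative symmetric bilinear forms such that $|Zu|^2=h(Z,Z)$ a.e.\ for every smooth $Z$. As $r\to0$,
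\[
H_r(x,v)\longrightarrow H(x,v):=h_x(v,v)\quad\text{in }L^1_{loc}(\Om\times\R^n).
\]
\end{lemma}

\begin{proof}
Put $H(x,v)=\sup_k|v\cdot\nabla d(u,p_k)(x)|^2$. For a.e.\ $x$ this is the square of a seminorm, and $|Zu|^2=H(\cdot,Z)$ by Lemma~\ref{lem:curves}. The convergence follows from \eqref{eq:dq} for constant fields and dominated convergence in $v$. Apply \eqref{eq:quad} to the images of $x$, $x+rv$, $x+rv'$, $x+r(v+v')$ and let $r\to0$. We get
\[
H(x,v+v')+H(x,v-v')\le2H(x,v)+2H(x,v')
\]
for a.e.\ $x$, first for rational and then for all $v,v'$. Replacing $(v,v')$ by $(v+v',v-v')$ gives the opposite inequality. So $H(x,\cdot)$ is a quadratic form.
\end{proof}

We write $|\nabla u|^2=\operatorname{tr}h$. Thus $H(x,v)\le|v|^2|\nabla u|^2(x)$ and $\int H(x,v)\vartheta(v)\ud v=|\nabla u|^2(x)$.

\section{Two-point energy and commutators}\label{sec:two}

In this section we bound the Euclidean energy of a harmonic map by its horizontal energy, assuming that the former is finite. We first derive a Green-type inequality for $D$, and then use it to estimate derivatives along commutators.

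Throughout the section $B=B_{R_0}$ is a ball with $R_0\le1$, the balls $B_R$ are concentric with it, and $u:B\to Y$ is a harmonic map in $W^{1,2}(B,Y)$. We assume that
\begin{equation}\label{eq:span}
\sum_{|I|\le s}(X_I(x)\cdot\xi)^2\ge c_0|\xi|^2,\qquad x\in B,\ \xi\in\R^n .
\end{equation}
Constants depend only on $n,m,s,c_0,R_0$ and an upper bound for the $C^{s+2}(\overline B)$-norms of the $X_i$, unless stated otherwise.

\subsection{A Green-type inequality}
For a vector field $Z$, let $Z_x$ and $Z_y$ denote its action in the first and in the second variable on $B\times B$. Put
\[
\widehat Z=Z_x+Z_y,\qquad\widehat L=\sum_{i=1}^m\widehat X_i^2+\widehat X_0=L_x+L_y+2\sum_{i=1}^m(X_i)_x(X_i)_y .
\]
In the coordinates $(x,v)$ given by $y=x+rv$ we have
\begin{equation}\label{eq:coord}
\widehat Z=Z^r:=Z(x)\cdot\nabla_x+\frac{Z(x+rv)-Z(x)}r\cdot\nabla_v,\qquad Z_y=\frac1r\,Z(x+rv)\cdot\nabla_v .
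\end{equation}
As $r\to0$, the coefficients of $Z^r$ converge in $C^\infty_{loc}(B\times\R^n)$ to those of
\[
Z^0:=Z(x)\cdot\nabla_x+\big((v\cdot\nabla)Z(x)\big)\cdot\nabla_v .
\]
We set $L^r=\sum_{i=1}^m(X_i^r)^2+X_0^r$ for $r\ge0$.

\begin{lemma}\label{lem:form}
The distributions $\Pi_{jk}=-\frac12\partial_{x_j}\partial_{y_k}D$ belong to $L^2_{loc}(B\times B)$. For a.e.\ $(x,y)$ the bilinear form $\Pi_{x,y}$ with these coefficients satisfies
\begin{equation}\label{eq:pi}
|\Pi_{x,y}(\xi,\zeta)|\le h_x(\xi,\xi)^{1/2}h_y(\zeta,\zeta)^{1/2},\qquad\xi,\zeta\in\R^n .
\end{equation}
In particular
\[
Q_{x,y}(\xi,\zeta):=h_x(\xi,\xi)+h_y(\zeta,\zeta)-2\Pi_{x,y}(\xi,\zeta)
\]
is a nonnegative quadratic form in $(\xi,\zeta)\in\R^{2n}$, bounded above by $2h_x(\xi,\xi)+2h_y(\zeta,\zeta)$.
\end{lemma}

\begin{proof}
Fix $\xi$ and $\zeta$. By \eqref{eq:quad},
\[
\frac{|D(x+t\xi,y+t\zeta)-D(x+t\xi,y)-D(x,y+t\zeta)+D(x,y)|}{t^2}\le2H_t(x,\xi)^{1/2}H_t(y,\zeta)^{1/2}.
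\]
As $t\to0$, the second difference quotient converges to $-2\Pi(\xi,\zeta)$ in distributions, and the right-hand side converges in $L^2_{loc}$ by \eqref{eq:dq}. This proves that $\Pi(\xi,\zeta)\in L^2_{loc}$ and that \eqref{eq:pi} holds a.e.\ for the given $\xi,\zeta$. We conclude by taking rational vectors and using continuity in $(\xi,\zeta)$.
\end{proof}

The symmetric expression mentioned in the introduction is
\[
S(x,y)=\sum_{i=1}^mQ_{x,y}(X_i(x),X_i(y))\ge0 .
\]

\begin{prop}\label{prop:green}
For every $0\le\phi\in C_c^\infty(B\times\R^n)$,
\begin{equation}\label{eq:green}
0\le\limsup_{r\to0}\,2\iint\phi(x,v)\frac{S(x,x+rv)}{r^2}\ud v\ud x\le\iint H\,(L^0)^*\phi\ud v\ud x .
\end{equation}
Consequently, for $0<R<R'\le R_0$,
\begin{equation}\label{eq:cacc}
\limsup_{r\to0}\int_{B_R}\int_{|v|<1}\frac{S(x,x+rv)}{r^2}\ud v\ud x\le\frac C{(R'-R)^2}\int_{B_{R'}}|\nabla u|^2\ud x,
\end{equation}
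and for $0\le\varphi\in C_c^\infty(B)$,
\begin{equation}\label{eq:bochner}
\int|\nabla u|^2L\varphi\ud x\ge-C\int|\nabla u|^2\big(\varphi+|X\varphi|\big)\ud x .
\end{equation}
\end{prop}

\begin{proof}
Apply \eqref{eq:sub} with $p=u(y)$ and integrate in $y$. This gives $L_xD\ge2e(u)(x)$ in distributions on $B\times B$. By symmetry $L_yD\ge2e(u)(y)$. Since $(X_i)_x(X_i)_yD=-2\Pi_{x,y}(X_i(x),X_i(y))$, we obtain $\widehat LD\ge2S$. In the coordinates $(x,v)$, and for small $r$, this yields
\[
2\iint\phi\,\frac{S(x,x+rv)}{r^2}\ud v\ud x\le\iint H_r\,(L^r)^*\phi\ud v\ud x .
\]
The functions $(L^r)^*\phi$ are supported in $\spt\phi$ and converge uniformly to $(L^0)^*\phi$. So \eqref{eq:green} follows from Lemma~\ref{lem:tensor}.

For \eqref{eq:cacc} take $\phi$ equal to $1$ on $B_R\times\{|v|<1\}$, supported in $B_{R'}\times\{|v|<2\}$, and with $\|\phi\|_{C^2}\le C(R'-R)^{-2}$.

For \eqref{eq:bochner} take $\phi=\varphi(x)\vartheta(v)$. We have $X_i^0\varphi=X_i\varphi$ for $0\le i\le m$, and $|X_0\varphi|\le C|X\varphi|$. The Leibniz rule therefore gives
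\[
\big|(L^0)^*\phi-\vartheta\,L\varphi\big|\le C\big(\varphi+|X\varphi|\big)\mathbf 1_{\{|v|<1\}} .
\]
Insert this in \eqref{eq:green} and integrate in $v$.
\end{proof}

Inequality \eqref{eq:bochner} is the analogue of the one behind \cite[Theorem 2.4.6]{ks}. It concerns the full gradient of $u$, but involves only horizontal derivatives of $\varphi$.

\subsection{Derivatives along commutators}

\begin{prop}\label{prop:bracket}
Let $A$ be one of the fields $X_1,\ldots,X_m$, let $V$ be a smooth vector field on $\overline B$, and put $Z=[A,V]$. For $0<R<R'\le R_0$,
\[
\int_{B_R}|Zu|^2\ud x\le\frac C{R'-R}\Big(\int_{B_{R'}}\big(|Au|^2+|Vu|^2\big)\ud x\Big)^{1/2}\Big(\int_{B_{R'}}|\nabla u|^2\ud x\Big)^{1/2},
\]
where $C$ depends also on $\|V\|_{C^2}$.
\end{prop}

\begin{proof}
Let $T(x,y)$ be the symmetric bilinear form of $Q_{x,y}$ evaluated on the vectors $(A(x),A(y))$ and $(V(x),-V(y))$ of $\R^{2n}$. By Lemma~\ref{lem:form} and the Cauchy--Schwarz inequality,
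\begin{equation}\label{eq:cs}
|T(x,y)|\le S(x,y)^{1/2}\big(2|Vu|^2(x)+2|Vu|^2(y)\big)^{1/2}.
\end{equation}
Put $g=h(A,V)\in L^1(B)$. Then
\begin{align*}
T(x,y)&=g(x)-g(y)+\Pi_{x,y}(A(x),V(y))-\Pi_{x,y}(V(x),A(y))\\
&=g(x)-g(y)-\tfrac12\big(A_xV_y-V_xA_y\big)D .
\end{align*}
We now use the operator identity
\begin{equation}\label{eq:cancel}
A_xV_y-V_xA_y=\widehat A\,V_y-\widehat V A_y-Z_y ,
\end{equation}
and pass to the coordinates $(x,v)$, in which $D=r^2H_r$. By \eqref{eq:coord} and Lemma~\ref{lem:tensor},
\[
\frac1r\,V_yD=V(x+rv)\cdot\nabla_vH_r\longrightarrow V(x)\cdot\nabla_vH=2h(V,v)
\]
in distributions on $B\times\R^n$. The same holds for $A$ and $Z$. The coefficients of $A^r$ and $V^r$ converge smoothly, so in distributions
\begin{equation}\label{eq:koszul}
\frac{T(x,x+rv)}r\longrightarrow h(Z,v)-v\cdot\nabla g-A^0\big[h(V,v)\big]+V^0\big[h(A,v)\big].
\end{equation}

Let $R''=(R+R')/2$. Choose $\eta\in C_c^\infty(B_{R''})$ with $0\le\eta\le1$, $\eta=1$ on $B_R$ and $|\nabla\eta|\le C/(R'-R)$. We test \eqref{eq:koszul} with
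\[
\phi(x,v)=\eta(x)\,\vartheta(v)\,Z(x)\cdot v .
\]
By the normalization of $\vartheta$, the first term on the right gives $\int\eta|Zu|^2\ud x$. In the other three terms we move the derivative onto $\phi$. For $|v|<1$ we have
\[
|g|+|h(V,v)|+|h(A,v)|\le C\big(|Au|+|Vu|\big)|\nabla u| .
\]
It follows that
\[
\int\eta|Zu|^2\ud x\le\frac C{R'-R}\int_{B_{R'}}\big(|Au|+|Vu|\big)|\nabla u|\ud x+C\limsup_{r\to0}\int_{B_{R''}}\int_{|v|<1}\frac{|T(x,x+rv)|}r\ud v\ud x .
\]
By \eqref{eq:cs}, H\"older's inequality and \eqref{eq:cacc} for the radii $R''<R'$, the last term is at most
\[
\frac C{R'-R}\Big(\int_{B_{R'}}|\nabla u|^2\ud x\Big)^{1/2}\Big(\int_{B_{R'}}|Vu|^2\ud x\Big)^{1/2}.
\]
H\"older's inequality in the first term completes the proof.
\end{proof}

\begin{remark}
For a smooth map into a Hilbert space, $T=\langle Au(x)-Au(y),Vu(x)+Vu(y)\rangle$ and \eqref{eq:koszul} is Koszul's formula for $h$. In general each of $r^{-1}A_xV_yD$ and $r^{-1}V_xA_yD$ contains a term $r^{-1}\nabla_v^2H_r$, which could not be handled without a rate of convergence for $H_r$. Identity \eqref{eq:cancel} shows that these terms cancel in the antisymmetric combination.
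\end{remark}

\begin{corol}\label{cor:apriori}
We have $\displaystyle\int_{B_{R_0/2}}|\nabla u|^2\ud x\le C\,E(u;B_{R_0})$.
\end{corol}

\begin{proof}
Put $F(R)=\int_{B_R}|\nabla u|^2$ and $M_k(R)=\sum_{|I|\le k}\int_{B_R}|X_Iu|^2$. Then $M_k\le CF$ for $k\le s$, and $c_0F\le M_s$ by \eqref{eq:span}. We may assume $s\ge2$. Proposition~\ref{prop:bracket} with $V=X_I$ gives
\[
M_{k+1}(R)\le\frac C{R'-R}\,M_k(R')^{1/2}F(R')^{1/2},\qquad1\le k<s .
\]
Apply this $s-1$ times, with equally spaced radii between $R$ and $R'$. With $\theta=2^{1-s}$, and by Young's inequality, we get
\[
F(R)\le\frac C{(R'-R)^2}M_1(R')^\theta F(R')^{1-\theta}\le\frac12F(R')+\frac{C\,M_1(R_0)}{(R'-R)^{2/\theta}} .
\]
Since $F(R_0)<\infty$, the standard iteration lemma \cite[Lemma 6.1]{giusti} absorbs the term $\frac12F(R')$ and gives $F(R_0/2)\le CM_1(R_0)$.
\end{proof}

\section{Improving regularity: from finite energy to the Lipschitz bound}\label{sec:reg}

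In this section we prove Theorem~\ref{thm:main}. We first show that every harmonic map has locally finite Euclidean energy, so that Section~\ref{sec:two} applies to it. We then deduce from \eqref{eq:bochner} that its gradient is bounded.

\subsection{Elliptic regularization}
Fix $x_0\in\Om$ and consider balls centred at $x_0$. Choose $R_0\le1$ so small that $B_{4R_0}\Subset\Om$ and that \eqref{eq:poinc} and \eqref{eq:span} hold on $B_{4R_0}$, for some $s$ and $c_0>0$.

\begin{prop}\label{prop:w12}
If $u:\Om\to Y$ is harmonic, then $u\in W^{1,2}(B_{R_0/2},Y)$ and
\[
\int_{B_{R_0/2}}|\nabla u|^2\ud x\le C(X,x_0,R_0)\,E(u;B_{4R_0}).
\]
\end{prop}

\begin{proof}
Write $E=E(\cdot\,;B_{4R_0})$, and let $\mathcal A$ be the class of maps in $HW^{1,2}_{loc}(\Om,Y)$ which agree with $u$ outside $\overline B_{3R_0}$. Fix $\chi\in C_c^\infty(B_{2R_0})$ with $\chi=1$ on $B_{R_0}$. For $0<\ep\le1$ let $E_\ep\ge E$ be the energy on $B_{4R_0}$ of the system
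\[
X^\ep=(X_1,\ldots,X_m,\ep\chi\partial_1,\ldots,\ep\chi\partial_n),
\]
with the value $+\infty$ if one of the derivatives does not exist. Put $I_\ep=\inf_{\mathcal A}E_\ep\ge E(u)$.

\smallskip
\emph{Claim: $I_\ep$ is finite and $I_\ep\to E(u)$ as $\ep\to0$.} Let $\omega_\sigma$, $\sigma<R_0$, be a standard mollifier. For $x\in B_{3R_0}$ let $u^\sigma(x)$ be the barycenter of the image under $u$ of the measure $\omega_\sigma(x-y)\ud y$. By \eqref{eq:bar},
\begin{equation}\label{eq:moll}
d(u^\sigma(x),u^\sigma(x'))\le\sup_f|\omega_\sigma*f(x)-\omega_\sigma*f(x')|,
\end{equation}
where $f=\psi\circ u$ and $\psi$ ranges over the $1$-Lipschitz functions vanishing at a fixed point of $Y$. These $f$ are bounded in $L^1(B_{4R_0})$, so $u^\sigma$ is Lipschitz. Also by \eqref{eq:bar},
\[
d(u^\sigma(x),u(x))\le\int\omega_\sigma(x-y)\,d(u(y),u(x))\ud y .
\]
The right-hand side tends to zero in $L^2(B_{3R_0})$, by continuity of translations in $L^2$.

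As in Friedrichs' lemma, $X_i(\omega_\sigma*f)(x)-\omega_\sigma*(X_if)(x)=\int k_\sigma(x,y)f(y)\ud y$, where
\[
k_\sigma(x,y)=(X_i(x)-X_i(y))\cdot\nabla\omega_\sigma(x-y)+\omega_\sigma(x-y)\dv X_i(y).
\]
This kernel is supported in $|x-y|\le\sigma$, is bounded by $C\sigma^{-n}$, and has zero integral in $y$. Therefore
\[
|X_i(\omega_\sigma*f)|\le\omega_\sigma*|X_iu|+Ca_\sigma,\qquad a_\sigma(x):=\fint_{B_\sigma(x)}\fint_{B_\sigma(x)}d(u(y),u(y'))\ud y\ud y' .
\]
The majorant is continuous and independent of $f$, and $a_\sigma\to0$ in $L^2(B_{3R_0})$. Integrating along the curves of $X_i$ and using \eqref{eq:moll}, we get $|X_iu^\sigma|\le\omega_\sigma*|X_iu|+Ca_\sigma$.

Take $\eta\in C_c^\infty(B_{3R_0})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{2R_0}$, and put $w^\sigma=(1-\eta)u+\eta u^\sigma\in\mathcal A$. By Lemma~\ref{lem:interp}(a), $\limsup_{\sigma\to0}E(w^\sigma)\le E(u)$. The map $w^\sigma$ is Lipschitz near $\spt\chi$, so $I_\ep\le E(w^\sigma)+C(\sigma,u)\ep^2$. Letting first $\ep\to0$ and then $\sigma\to0$ proves the claim.

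\smallskip
For $w,w'\in\mathcal A$ the midpoint map belongs to $\mathcal A$. Lemma~\ref{lem:interp}(b) and \eqref{eq:poinc} thus give
\begin{equation}\label{eq:uc}
\int d^2(w,w')\ud x\le C\big(E_\ep(w)+E_\ep(w')-2I_\ep\big).
\end{equation}
So a minimizing sequence for $E_\ep$ is Cauchy in $L^2$, and by lower semicontinuity its limit $u_\ep\in\mathcal A$ is a minimizer. Inequality \eqref{eq:uc} also holds with $E$ and $E(u)$ in place of $E_\ep$ and $I_\ep$. Hence
\[
\int d^2(u_\ep,u)\ud x\le C\big(I_\ep-E(u)\big)\longrightarrow0 .
\]

On $B_{R_0}$ the map $u_\ep$ is harmonic for $X^\ep$ and lies in $W^{1,2}$. The systems $X^\ep$ satisfy \eqref{eq:span} with the same $s$ and $c_0$, and they are bounded in $C^{s+2}$. Corollary~\ref{cor:apriori} therefore gives $\int_{B_{R_0/2}}|\nabla u_\ep|^2\le CI_\ep$ with $C$ independent of $\ep$. The assertion follows by lower semicontinuity.
\end{proof}

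\subsection{Boundedness of the gradient}
At this point $|\nabla u|^2$ is only known to be integrable. We therefore use the fundamental solution instead of Moser's iteration.

\begin{lemma}\label{lem:sup}
Let $B\Subset\Om$ be a ball, and let $0\le f\in L^1(B)$ satisfy
\[
\int fL\varphi\ud x\ge-\Lambda\int f\big(\varphi+|X\varphi|\big)\ud x,\qquad0\le\varphi\in C_c^\infty(B).
\]
There are a concentric ball $B'\subset B$ and a constant $C$, depending only on $X$, $B$ and $\Lambda$, such that $\|f\|_{L^\infty(B')}\le C\|f\|_{L^1(B)}$.
\end{lemma}

\begin{proof}
We may assume $n\ge3$. Otherwise we add two variables, on which $f$ does not depend, and add their coordinate fields to the system. After shrinking $B$ we may also use the facts of Section~\ref{sec:hor} on $B$. Put $K(x,y)=\Gamma(x,y)+|X\Gamma(\cdot,y)|(x)$ and fix $1<\gamma<N/(N-1)$. Summing \eqref{eq:gamma} over dyadic $d_X$-annuli and using the doubling property, we find
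\[
\sup_x\int_BK(x,y)^\gamma\ud y+\sup_y\int_BK(x,y)^\gamma\ud x\le C\sum_{j\ge0}2^{-j(\gamma-N(\gamma-1))}<\infty .
\]
By Young's inequality for kernels, $K$ maps $L^q(B)$ to $L^{\tilde q}(B)$ whenever $1\le q\le\tilde q\le\infty$ and $1/q-1/\tilde q\le1-1/\gamma$.

Let $\eta,g\in C_c^\infty(B)$ be nonnegative, and put $G=\int\Gamma(\cdot,y)g(y)\ud y$. Then $G\ge0$ and $LG=-g$, so $G$ is smooth. The hypothesis with $\varphi=\eta G$ gives
\[
\int\eta fg\ud x\le C_\eta\int_{\spt\eta}f\big(G+|XG|\big)\ud x\le C_\eta\int g(y)\int_{\spt\eta}K(x,y)f(x)\ud x\ud y .
\]
As $g$ is arbitrary, $\eta(y)f(y)\le C_\eta\int_{\spt\eta}K(x,y)f(x)\ud x$ for a.e.\ $y$. So an $L^q$-bound for $f$ on a ball gives an $L^{\tilde q}$-bound on any smaller concentric ball. Finitely many steps lead from $q=1$ to $\tilde q=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an open set $U''$ with $U\Subset U''\Subset U'$. For $x_0\in\overline U$ take $R_0$ as above, with $B_{4R_0}\subset U''$. By Proposition~\ref{prop:w12}, the results of Section~\ref{sec:two} apply to $u$ on $B_{R_0/2}$. In particular \eqref{eq:bochner} holds there. Lemma~\ref{lem:sup} and Proposition~\ref{prop:w12} give a ball $B'$ centred at $x_0$, independent of $u$, on which
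\[
|\nabla u|^2\le C\,E(u;U'')\quad\text{a.e.}
\]
The functions $d(u,p_k)$ of Lemma~\ref{lem:curves} then have representatives on $B'$ with Lipschitz constant $(CE(u;U''))^{1/2}$. Taking the supremum over $k$, we see that $u$ is Lipschitz with this constant off a null set. Since $Y$ is complete, it has a representative with the same constant on $B'$.

Finitely many such balls cover $\overline U$, so $\sup_U(\Lip u)^2\le CE(u;U'')$. Finally, $E(u;U'')\le E(u;U')$, and \eqref{eq:sub} with a cut-off function gives $E(u;U'')\le C\int_{U'}d^2(u,p)\ud x$ for every $p\in Y$.
\end{proof}

\section{Carnot groups}\label{sec:carnot}

In this section we prove Theorem~\ref{thm:ks} and Corollary~\ref{cor:liouville}. The main point is that, for a CAT(0) target, the higher layers do not contribute to the Korevaar--Schoen limit. We use exponential coordinates, in which the Lebesgue measure is bi-invariant, and we denote the identity of $\G$ by $0$.

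\begin{proof}[Proof of Theorem~\ref{thm:ks}]
Suppose first that $e_{r_j}(u)$ is bounded in $L^1(U)$ for some $r_j\to0$. We may assume that $e_{r_j}(u)^{1/2}\rightharpoonup g$ in $L^2(U)$. Let $\omega\in C_c^\infty(B_1^\rho)$ have integral one, and let $\omega_r$ be its mass preserving dilation. For a $1$-Lipschitz $\psi$ put $f=\psi\circ u$ and $f_r(x)=\int f(y)\omega_r(y^{-1}x)\ud y$. Then
\[
|X_if_r(x)|=\Big|\int\big(f(y)-f(x)\big)(X_i\omega_r)(y^{-1}x)\ud y\Big|\le C\,e_r(u)(x)^{1/2}.
\]
In the limit $|X_if|\le Cg$ on $U$. Hence $u\in HW^{1,2}_{loc}(U,Y)$.

Conversely, let $u\in HW^{1,2}_{loc}(\Om,Y)$ and $0\le\varphi\in C_c(\Om)$. For $z,z'\in\G$ and small $r$ put
\[
d_r(z,z')=\frac1r\Big(\int\varphi(x)\,d^2\big(u(x\,\delta_rz),u(x\,\delta_rz')\big)\ud x\Big)^{1/2}.
\]
This is the distance between two points in a rescaled copy of $L^2(\varphi\ud x;Y)$, which is a CAT(0) space \cite[Proposition 3.10]{sturm}.

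Every $z\in\G$ is a product of a bounded number of elements $\exp\xi$ with $\xi\in\mathfrak g_1$ and $|\xi|\le C\rho(z)$, see \cite[Lemma 1.40]{fs}. By \eqref{eq:dq}, the $L^2$-norm of $x\mapsto d(u(xz),u(x))$ on a fixed neighbourhood of $\spt\varphi$ is therefore at most $C\rho(z)$, when $\rho(z)$ is small. The change of variables $x\mapsto x\,\delta_rz$ and the uniform continuity of $\varphi$ now give
\[
d_r(z,z')\le C\rho(z^{-1}z'),\qquad d_r(z,z')^2-d_r(0,z^{-1}z')^2\to0\quad\text{as }r\to0 .
\]
The first bound holds on any compact set once $r$ is small, with $C$ independent of that set. By the Arzel\`a--Ascoli theorem, every sequence $r\to0$ has a subsequence along which $d_r$ converges locally uniformly to a left-invariant pseudodistance $d_0$. Writing $\|z\|=d_0(0,z)$ and using \eqref{eq:dq}, we have
\[
\|z\|\le C\rho(z),\qquad\|\exp\xi\|^2=q(\xi):=\int\varphi\,|\xi u|^2\ud x\quad\text{for }\xi\in\mathfrak g_1 .
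\]

\smallskip
\emph{Claim: $\|z\|^2=q(z^{(1)})$ for all $z\in\G$.} Call a sequence $(z_j)_{j\in\mathbb Z}$ \emph{straight} if $d_0(z_j,z_k)=c|j-k|$ for some $c\ge0$. For such a sequence, \eqref{eq:cn} shows that in the rescaled $L^2$-spaces the distance from the point representing $z_j$ to the midpoint of those representing $z_{j\pm1}$ tends to zero. By \eqref{eq:conv}, the function $j\mapsto d_0(z_j,z_j')$ is therefore convex for any two straight sequences. If it is $o(|j|)$, it is constant.

Let $a=\exp\xi$ with $\xi\in\mathfrak g_1$, and let $z\in\G$. The sequences $(a^j)$ and $(za^j)$ are straight. As $j\to\pm\infty$,
\[
d_0(a^j,za^j)=\|a^{-j}za^j\|\le C|j|\,\rho\big(a^{\mp1}(\delta_{1/|j|}z)\,a^{\pm1}\big)=o(|j|).
\]
Hence $\|a^{-1}za\|=\|z\|$. Such elements $a$ generate $\G$, so $d_0$ is bi-invariant. Consequently $(a^jz)$ is straight too. Its distance from $(za^j)$ is at most $2\|z\|$ and vanishes at $j=0$, so $d_0(az,za)=0$. Thus $\{\|\cdot\|=0\}$ is a normal subgroup with abelian quotient. It therefore contains $[\G,\G]=\exp(\mathfrak g_2\oplus\cdots\oplus\mathfrak g_s)$, and the claim follows.

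\smallskip
By the claim, $d_0$ does not depend on the subsequence, and $q^{1/2}$ is a seminorm. Inequality \eqref{eq:quad} passes to $d_0$ and gives $q(\xi+\zeta)+q(\xi-\zeta)\le2q(\xi)+2q(\zeta)$. As in Lemma~\ref{lem:tensor}, $q$ is a quadratic form. Using \eqref{eq:basis} we conclude that
\[
\int\varphi\,e_r(u)\ud x=\frac12\fint_{B_1^\rho}d_r(0,z)^2\ud z\longrightarrow\frac12\fint_{B_1^\rho}q(z^{(1)})\ud z=\sum_{i=1}^mq(X_i)=\int\varphi\,e(u)\ud x .
\]
In particular the Korevaar--Schoen energy on $U\Subset\Om$, that is, the supremum of these limits over $\varphi\in C_c(U)$ with $0\le\varphi\le1$, equals $E(u;U)$. Its minimizers are harmonic in the sense of Definition~\ref{def:harm}, and Theorem~\ref{thm:main} applies to them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
The map $u\circ\delta_R$ is harmonic in $B_2^\rho$, and $|Z(u\circ\delta_R)|=R^k|Zu|\circ\delta_R$. So the estimate follows from Theorem~\ref{thm:main} with $U=B_1^\rho$ and $U'=B^\rho_{3/2}$. Under the growth assumption, letting $R\to\infty$ gives $|Zu|=0$ a.e.\ for all $Z\in\mathfrak g_j$ with $j\ge k$. Since $u$ is continuous, $u(x\exp Z)=u(x)$ for all $x$ and all such $Z$. These elements $\exp Z$ generate $\exp(\mathfrak g_k\oplus\cdots\oplus\mathfrak g_s)$.
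\end{proof}

\end{document}
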